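\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The peak sidelobe level of binary arrays]
{The peak sidelobe level of binary arrays\\tends to infinity in dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary: 94A55; Secondary: 42A05, 42B05, 11B83}

\begin{abstract}
Turyn conjectured that only finitely many binary sequences have all out-of-phase aperiodic autocorrelations bounded by a given constant. We prove the corresponding statement for binary arrays of dimension at least two. A two-dimensional binary array with $V$ entries has an out-of-phase autocorrelation of magnitude at least $c\sqrt{\log V}$, and in higher dimensions the bound is a fixed power of $V$. We also bound the merit factor from above. For a binary array of size $m\times n$ with $2\le m\le n$ it is $O(mn\,(m/n)^{1/20})$, and for a $d$-dimensional array of size $n\times\cdots\times n$ with entries of unit magnitude it is $O(\sqrt{d}\,n^2)$. All constants are absolute.
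\end{abstract}

\maketitle

\section{Introduction}

An \emph{array of size $n_1\times\cdots\times n_d$} is a family $A=(a_i)$ of complex numbers, indexed by $i\in\Z^d$, that vanishes outside the box given by $0\le i_k<n_k$. We require every side $n_k$ to be at least~$2$, and call $d$ the \emph{dimension} and $V:=n_1\cdots n_d$ the \emph{volume} of $A$. An array of dimension~$1$ is a \emph{sequence}. We say that $A$ is \emph{unimodular} if all entries in the box have magnitude~$1$, and \emph{binary} if they all belong to $\{1,-1\}$. The \emph{aperiodic autocorrelations} of $A$ are the numbers
\[
C_A(u):=\sum_{i}a_{i+u}\overline{a_i}\quad\mbox{for $u\in\Z^d$}.
\]
Applications to radar and synchronisation call for arrays for which these numbers are small whenever $u\ne0$. The two usual measures are the \emph{peak sidelobe level} and the \emph{merit factor},
\[
M(A):=\max_{u\ne0}\,\abs{C_A(u)}\quad\mbox{and}\quad
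F(A):=\frac{V^2}{\sum_{u\ne0}\abs{C_A(u)}^2},
\]
and the basic problem is to decide how small $M(A)$ and how large $F(A)$ can be.

Most of what is known comes from constructions. The argument of Moon and Moser~\cite{MM} shows that a random binary array has $M(A)=O(\sqrt{V\log V})$. Schmidt~\cite{Sch} proved that two families of two-dimensional binary arrays have asymptotic merit factor $36/13$. Katz~\cite{Katz} improved this value by extending the work of Jedwab, Katz, and Schmidt~\cite{JKS} on sequences. According to a recent preprint~\cite{OAI1}, the largest merit factor of a binary sequence tends to infinity with its length. By taking products, the same then holds in each fixed dimension as all sides grow.

Results in the opposite direction are scarce. A binary array with $M(A)=1$ is a \emph{Barker array}. Davis, Jedwab, and Smith~\cite{DJS} proved the conjecture of Alquaddoomi and Scholtz~\cite{AS} that in dimension~$2$ such an array has size $2\times2$, and a proof that Barker sequences have length at most~$13$ was recently announced~\cite{OAI2}. Turyn~\cite{Tur} conjectured that, for each $K$, only finitely many binary sequences satisfy $M(A)\le K$ (see also the survey~\cite{Sur}). In dimension~$2$, the minimum of $M(A)$ was computed for $V\le49$ in~\cite{RM}. As far as we know, finiteness has not been established for any $K\ge2$ in any dimension.

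The situation for the merit factor is similar. If $A$ is binary, then $C_A(u)$ has the same parity as its number of nonzero terms. Hence at least $V-1$ out-of-phase autocorrelations are odd, and
\begin{equation}
F(A)\le \frac{V^2}{V-1}.   \label{eqn:parity}
\end{equation}
We are not aware of an earlier upper bound of smaller order than $V$.

In this paper we prove the analogue of Turyn's conjecture in every dimension $d\ge2$. Theorem~\ref{thm:main} states that, for an absolute constant $c>0$, every binary array satisfies
\[
M(A)\ge\begin{cases}
c\sqrt{\log V}&\mbox{for $d=2$}\\
c\,V^{1/300}&\mbox{for $d\ge3$},
\end{cases}
\]
whatever its shape. We also improve~\eqref{eqn:parity} by a power. For binary arrays of size $m\times n$ with $m\le n$ we gain a factor of order $(n/m)^{1/20}$ (Theorem~\ref{thm:thin}). For unimodular arrays of size $n\times\cdots\times n$ we show that $F(A)=O(\sqrt d\,n^2)$ (Theorem~\ref{thm:merit}). For fixed $d$, the least peak sidelobe level of a binary array of this size therefore lies between constant multiples of $V^{1/2-1/d}$ and $\sqrt{V\log V}$. For the arrays of size $2\times\cdots\times2$ considered by Gulliver and Parker~\cite{GP}, the bound of order $2^d$ in~\eqref{eqn:parity} is replaced by $O(\sqrt d)$. Our method does not apply to sequences, for which Turyn's conjecture remains open.

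The proofs regard the generating function of $A$ as a family of polynomials in one variable, parametrised by a torus. If the autocorrelations are very small, then the number of zeros of these polynomials in the unit disc can hardly vary across the family. Jensen's formula then shows that their constant terms are small. But the constant terms form the generating function of a face of $A$, whose $L^2$ norm is known. When the shortest side of $A$ is large, this is already a contradiction. When it is small, we instead obtain a binary sequence whose spectrum nearly vanishes on a few long arcs, and we exclude this by a quantitative form of a periodicity theorem of Szeg\H{o}.


\section{Slices of an Array}
\label{sec:slices}

We write $X\ll Y$ or $Y\gg X$ if $X\le CY$ for an absolute constant $C$. In particular, $C$ does not depend on the dimension. We put $\T:=\R/\Z$ and $e(x):=e^{2\pi\sqrt{-1}\,x}$, and denote by $\abs{G}$ the Lebesgue measure of a subset $G$ of a torus. An integral with no stated domain extends over the whole torus.

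Let $A=(a_{ij})$ be a unimodular array of size $n_1\times\cdots\times n_d$, where $d\ge2$, $i\in\Z$, and $j\in\Z^{d-1}$. We always order the sides so that $n_1\le\cdots\le n_d$, and write
\[
m:=n_1,\qquad N:=m-1,\qquad \lambda:=(n_2^2+\cdots+n_d^2)^{1/2}.
\]
If $d=2$, we write $n$ for $n_2$. The \emph{slice} of $A$ at $y\in\T^{d-1}$ is the polynomial
\[
P_y(z):=V^{-1/2}\sum_{i,j}a_{ij}\,z^i\,e(j\cdot y),
\]
which has degree at most $N$. Define
\[
f(x,y):=P_y(e(x))\quad\mbox{and}\quad
g(x,y):=\abs{f(x,y)}^2-1=\sum_{u=-N}^{N}g_u(y)\,e(ux).
\]
The function $g$ has mean zero, and its Fourier coefficient at $(u,v)\ne0$ is $C_A(u,v)/V$. Therefore the quantities
\[
\eta:=F(A)^{-1/2}\quad\mbox{and}\quad\delta(y):=\bigg(\sum_{u=-N}^N\abs{g_u(y)}^2\bigg)^{1/2}
\]
are related by $\int\delta^2=\eta^2$. In particular, $\int\delta\le\eta$.

Our main object of study is the constant term $b(y):=P_y(0)$. It is the normalised generating function of the face $i=0$ of $A$, so that
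\begin{equation}
\int\abs{b}^2=\frac1m.   \label{eqn:face}
\end{equation}
By Parseval's identity for $P_y$, we also have
\begin{equation}
\abs{b(y)}^2\le1+g_0(y)\le1+\delta(y).   \label{eqn:b_trivial}
\end{equation}

We call $y$ \emph{regular} if $\delta(y)^2\le1/(8m)$. In that case the Cauchy--Schwarz inequality gives
\begin{equation}
\abs{g(x,y)}\le\tfrac12\quad\mbox{for all $x\in\T$},   \label{eqn:regular}
\end{equation}
so that $P_y$ has no zero on the unit circle. For regular $y$, let $w(y)$ be the number of zeros of $P_y$ in the open unit disc, counted with multiplicity, and put
\[
\Delta(y):=\max\Big\{0,\,1-\frac{2w(y)}{N}\Big\}.
\]
Let $Y$ be the set of regular points and let $Z$ be its complement. On $Z$ we have $1\le8m\delta^2$ and $\delta\le2m\delta^2$. With~\eqref{eqn:b_trivial}, this gives
\begin{equation}
\abs{Z}\le8m\eta^2\quad\mbox{and}\quad\int_Z\abs{b}^2\le10m\eta^2.   \label{eqn:Z}
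\end{equation}
In dimension~$2$ we can say more about the shape of $Z$.

\begin{lemma}
\label{lem:arcs}
If $d=2$, then $Z$ is covered by at most $24mn\eta^2$ arcs of length $2/n$.
\end{lemma}
\begin{proof}
Let $\{y_1,\dots,y_R\}$ be a maximal subset of $Z$ whose points are at mutual distance at least $1/n$. The arcs of length $2/n$ centred at these points cover $Z$. The large sieve inequality~\cite{MV} asserts that
\[
\sum_{k=1}^R\abs{h(y_k)}^2\le(L+n)\int\abs{h}^2
\]
for every trigonometric polynomial $h$ whose frequencies lie among $L$ consecutive integers. Apply this to each $g_u$ with $L=2n-1$ and sum over $u$. We obtain $R/(8m)\le\sum_k\delta(y_k)^2\le3n\eta^2$.
\end{proof}


\section{The Zeros of a Slice}

Our first lemma shows that a slice of nearly constant magnitude on the unit circle has a small constant term, unless it has few zeros in the unit disc. The model for this phenomenon is the construction of Huffman~\cite{Huf}, in which $g_u$ vanishes for $0<\abs{u}<N$ and the zeros lie on two circles.

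\begin{lemma}
\label{lem:jensen}
Let $y$ be regular, let $0<\rho\le1$, and write $r:=\rho^{1/N}$. Then
\begin{equation}
\abs{b(y)}^2\le5\rho^{1-\Delta(y)}\bigg(1+\sum_{u=1}^N\abs{g_u(y)}^2r^{-2u}\bigg).   \label{eqn:J1}
\end{equation}
Consequently,
\begin{equation}
\abs{b(y)}^2\le8\rho^{1-\Delta(y)}\quad\mbox{if $\rho\ge\delta(y)$},   \label{eqn:J2}
\end{equation}
and
\begin{equation}
\abs{b(y)}^2\le8\,(\delta(y)+\Delta(y)).   \label{eqn:J3}
\end{equation}
\end{lemma}
\begin{proof}
We suppress the dependence on $y$. For a nonzero polynomial $Q$ with leading coefficient $q$, Jensen's formula reads
\[
J_Q(r):=\int\log\abs{Q(re(x))}\,dx=\log\abs{q}+\sum_{\alpha}\log\max\{r,\abs{\alpha}\},
\]
where $\alpha$ runs over the zeros of $Q$. Hence $J_Q(r)\ge\log\abs{Q(0)}$. Moreover, if $Q$ has $k$ zeros in the open unit disc, then $J_Q(r)\ge J_Q(1)+k\log r$.

The polynomial $P^*(z):=z^N\overline{P(1/\overline z)}$ has $N-w$ zeros in the open unit disc, and $J_{P^*}(1)\ge-\frac12\log2$ by~\eqref{eqn:regular}. It follows that
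\[
J_P(r)+J_{P^*}(r)\ge\log\abs{b}+(N-w)\log r-\tfrac12\log2.
\]
On the other hand, $P(z)P^*(z)=z^N(1+\sum_ug_uz^u)$. Concavity of the logarithm and Parseval's identity therefore give
\[
J_P(r)+J_{P^*}(r)\le N\log r+\tfrac12\log\Big(\abs{1+g_0}^2+\sum_{u\ne0}\abs{g_u}^2r^{2u}\Big).
\]
Since $\abs{g_0}\le\frac12$ and $\abs{g_{-u}}=\abs{g_u}$, comparison of the two bounds yields
\[
\abs{b}^2\le2r^{2w}\bigg(\frac94+2\sum_{u=1}^N\abs{g_u}^2r^{-2u}\bigg).
\]
This proves~\eqref{eqn:J1}, because $r^{2w}=\rho^{2w/N}\le\rho^{1-\Delta}$. If $\rho\ge\delta$, then the sum in~\eqref{eqn:J1} is at most $\frac12$, which proves~\eqref{eqn:J2}. Finally, $\rho^{1-\Delta}\le(1-\Delta)\rho+\Delta$ by the inequality of the arithmetic and geometric means. Letting $\rho$ decrease to $\delta$ in~\eqref{eqn:J2}, we obtain~\eqref{eqn:J3}.
\end{proof}

Next we show that $w(y)$ varies little when the merit factor is large. We use a smoothed winding number whose derivative involves only the points at which $\abs{f}$ is small. This device is familiar from the theory of Ginzburg--Landau vortices (see~\cite{JS} for related estimates).

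\begin{lemma}
\label{lem:winding}
There is a smooth function $W:\T^{d-1}\to\R$ that agrees with $w$ on $Y$ and satisfies
\[
\int\abs{\nabla W}\ll m\lambda\eta^2,
\]
where $\abs{\nabla W}$ is the Euclidean norm of the gradient.
\end{lemma}
\begin{proof}
Number the coordinates of $(x,y)$ from $1$ to $d$, and let $\partial_k$ be differentiation in the $k$th coordinate. Fix a smooth function $\psi:\R\to\R$ with $\psi(s)=1/s$ for $s\ge\frac12$, and define
\[
\omega_k:=\psi(\abs{f}^2)\,\im(\overline f\,\partial_kf)\quad\mbox{and}\quad
W(y):=\frac1{2\pi}\int\omega_1(x,y)\,dx.
\]
For regular $y$ we have $W(y)=w(y)$, by~\eqref{eqn:regular} and the argument principle. Writing $s=\abs{f}^2$, we find by the product rule that
\[
\partial_k\omega_1-\partial_1\omega_k=2\,\big(\psi(s)+s\psi'(s)\big)\,\im\big(\overline{\partial_kf}\,\partial_1f\big).
\]
The factor $\psi(s)+s\psi'(s)$ is bounded, and vanishes outside the set
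\[
B:=\{(x,y)\in\T^d:\abs{f(x,y)}^2<\tfrac12\}.
\]
Since $\partial_1\omega_k$ has integral zero with respect to $x$, we conclude that
\begin{equation}
\int\abs{\nabla W}\ll\int_B\abs{\partial_1f}\,\bigg(\sum_{k=2}^d\abs{\partial_kf}^2\bigg)^{1/2}.   \label{eqn:gradW}
\end{equation}

Let $K$ be the Fej\'er kernel whose Fourier coefficient at $u$ is $\max\{0,1-\abs{u}/n_k\}$. It is nonnegative and has integral~$1$. For $0\le u\le n_k$, the Fourier coefficient of $n_k\,e(n_kt)K(t)$ at $u$ equals $u$. Hence $\abs{\partial_kf}\le2\pi n_k\,(K*\abs{f})$, where the convolution is taken in the $k$th coordinate. By the Cauchy--Schwarz inequality,
\[
\abs{\partial_kf}^2\le4\pi^2n_k^2\,(K*\abs{f}^2)=4\pi^2n_k^2\,(1+K*g).
\]
The $L^2$ norm of $K*g$ is at most $\eta$. Also $\abs{B}\le4\eta^2$, because $\abs{g}>\frac12$ on $B$. Therefore
\[
\int_B\abs{\partial_kf}^2\le4\pi^2n_k^2\,\big(\abs{B}+\abs{B}^{1/2}\eta\big)\le24\pi^2n_k^2\eta^2
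\quad\mbox{for $1\le k\le d$}.
\]
The lemma follows by applying the Cauchy--Schwarz inequality to~\eqref{eqn:gradW}.
\end{proof}

To \emph{reverse} $A$ is to replace $a_{ij}$ by $a_{N-i,j}$. This changes $P_y(z)$ to $z^NP_y(1/z)$, and so changes $w(y)$ to $N-w(y)$. It preserves $M(A)$, $F(A)$, and $\delta(y)$.

\begin{lemma}
\label{lem:Delta}
After reversing $A$ if necessary, we have
\[
\int_Y\Delta\ll\lambda\eta^2,
\]
and, if $d=2$, also $\Delta(y)\ll n\eta^2$ for every $y\in Y$.
\end{lemma}
\begin{proof}
Take $W$ as in Lemma~\ref{lem:winding}, and let $W_0$ be its mean. The function $N-W$ has the properties stated in that lemma for the reversed array, so we may assume that $W_0\ge N/2$. Then
\[
\Delta(y)\le\frac2N\,\abs{W(y)-W_0}\le\frac4m\,\abs{W(y)-W_0}\quad\mbox{for $y\in Y$}.
\]
If $d=2$, then $\abs{W(y)-W_0}\le\int\abs{W'}$ for all $y$, which gives the second assertion.

For the first assertion we use Pisier's inequality~\cite[Ch.~2]{Pis}: if $X$ is a standard Gaussian vector of any dimension and $h$ is smooth with bounded gradient, then
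\[
\mathbb{E}\,\abs{h(X)-\mathbb{E}\,h(X)}\le\sqrt{\pi/2}\;\mathbb{E}\,\abs{\nabla h(X)}.
\]
Take $h(t_2,\dots,t_d)=W(\Phi(t_2),\dots,\Phi(t_d))$, where $\Phi$ is the standard normal distribution function. Since $0<\Phi'\le(2\pi)^{-1/2}$, we obtain $\int\abs{W-W_0}\le\frac12\int\abs{\nabla W}$. Now apply Lemma~\ref{lem:winding}.
\end{proof}


\section{Bounds for Unimodular Arrays}

In this section we compare the estimates for $b$ with the identity~\eqref{eqn:face}. We begin with a bound that holds in every dimension.

\begin{theorem}
\label{thm:merit}
Let $A$ be a unimodular array of size $n_1\times\cdots\times n_d$, where $d\ge2$ and $2\le n_1\le\cdots\le n_d$. Then
\[
F(A)\ll n_1\,(n_2^2+\cdots+n_d^2)^{1/2}.
\]
\end{theorem}
\begin{proof}
Reverse $A$ if Lemma~\ref{lem:Delta} requires it. From~\eqref{eqn:face},~\eqref{eqn:Z}, and~\eqref{eqn:J3} we have
\[
\frac1m\le8\int_Y(\delta+\Delta)+10m\eta^2\ll\eta+\lambda\eta^2,
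\]
since $m\le\lambda$. Hence $\eta^2\gg1/m^2$ or $\eta^2\gg1/(m\lambda)$. In both cases $F(A)\ll m\lambda$.
\end{proof}

At most $\prod_k(2n_k-1)$ autocorrelations of $A$ are nonzero, so that
\begin{equation}
M(A)^2\ge\frac1{F(A)}\prod_{k=1}^d\frac{n_k^2}{2n_k-1}\ge\frac{V}{2^dF(A)}.   \label{eqn:MF}
\end{equation}
If all sides equal $n$, Theorem~\ref{thm:merit} therefore gives
\[
F(A)\ll\sqrt d\,n^2\quad\mbox{and}\quad M(A)\gg 2^{-d/2}d^{-1/4}\,n^{d/2-1}.
\]
For $d=2$ the latter bound does not grow. The next theorem overcomes this by using the weighted estimate~\eqref{eqn:J1}. In effect, that estimate depends only on the $g_u$ for which $N-u$ is of order at most $m/\log m$.

\begin{theorem}
\label{thm:plane}
Let $A$ be a unimodular array of size $m\times n$, where $2\le m\le n$. Then
\[
F(A)\ll m^2+n\log m\quad\mbox{and}\quad M(A)\gg\sqrt{\log m}.
\]
\end{theorem}
\begin{proof}
Reverse $A$ if Lemma~\ref{lem:Delta} requires it. In both parts of the proof we shall have
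\begin{equation}
\Delta(y)\le\frac1{4\log m}<\frac12\quad\mbox{for all $y\in Y$}.   \label{eqn:small_Delta}
\end{equation}
Whenever this holds and $0<\eps\le1$, we have $(m/\eps)^{\Delta(y)}\le e^{1/4}\eps^{-1/2}$, and so
\begin{equation}
\rho^{1-\Delta(y)}\le2\eps^{-1/2}\rho\quad\mbox{for $y\in Y$ and $\eps/m\le\rho\le1$}.   \label{eqn:rho}
\end{equation}

To prove the first bound, let $\eps>0$ be a small absolute constant, and suppose that $\eta\le\eps/m$ and $n\eta^2\le\eps/\log m$. If $\eps$ is small enough, then~\eqref{eqn:small_Delta} follows from Lemma~\ref{lem:Delta}. For $y\in Y$ apply~\eqref{eqn:J2} and~\eqref{eqn:rho} with $\rho=\delta(y)+\eps/m$. Together with~\eqref{eqn:face} and~\eqref{eqn:Z}, this gives
\[
\frac1m\le16\,\eps^{-1/2}\Big(\eta+\frac\eps m\Big)+10m\eta^2\le\frac{32\sqrt\eps+10\eps^2}{m},
\]
which is false for small $\eps$. Hence $F(A)\le\max\{m^2/\eps^2,(n\log m)/\eps\}$.

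We turn to the second bound. The displacement between opposite corners of the box shows that $M(A)\ge1$, so we may assume that $m$ is large. Suppose that $M(A)^2\le\kappa\log m$, where $\kappa>0$ is a small absolute constant. By~\eqref{eqn:MF},
\begin{equation}
\eta^2\le\frac{4\kappa\log m}{mn},   \label{eqn:eta_psl}
\end{equation}
so that Lemma~\ref{lem:Delta} again gives~\eqref{eqn:small_Delta}. We estimate the integrals of $\abs{b}^2$ over $Y$ and over $Z$ separately.

Put $\eps:=10^{-4}$, $\rho:=\eps/m$, and $r:=\rho^{1/N}$. Since $m$ is large, $1-r^2\ge(\log m)/m$. For $u\ne0$, Parseval's identity gives $\int\abs{g_u}^2\le2nM(A)^2/(mn)^2$. Hence
\[
\int\sum_{u=1}^N\abs{g_u}^2r^{-2u}
\le\frac{2M(A)^2}{m^2n}\cdot\frac{\rho^{-2}}{1-r^2}
\le\frac{2\kappa}{\eps^2}\cdot\frac mn\le1,
\]
provided that $\kappa\le\eps^2/2$. From~\eqref{eqn:J1} and~\eqref{eqn:rho} we obtain
\begin{equation}
\int_Y\abs{b}^2\le\frac{20\sqrt\eps}{m}=\frac1{5m}.   \label{eqn:on_Y}
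\end{equation}

For the integral over $Z$ we use the trigonometric Remez inequality of Erd\'elyi (see~\cite[Sec.~5.1]{BE}). It provides an absolute constant $C_0$ with the following property. If a real trigonometric polynomial of degree at most $n$ has magnitude at most~$1$ outside a subset of $\T$ of measure at most $s\le\frac14$, then it has magnitude at most $\exp(C_0ns)$ everywhere.

By~\eqref{eqn:Z} and~\eqref{eqn:eta_psl} we have $\abs{Z}\le32\kappa(\log m)/n\le\frac14$. Applying~\eqref{eqn:J2} and~\eqref{eqn:rho}, now with $\rho=m^{-1/2}$ and $\eps=1$, we see that $\abs{b}^2\le16m^{-1/2}$ on $Y$. The Remez inequality for $\abs{b}^2$ then shows that
\[
\abs{b}^2\le16\,m^{-1/2+32C_0\kappa}\le16\,m^{-1/4}
\]
on all of $\T$, provided that $\kappa\le1/(128C_0)$. Since $m$ is large and $n\ge m$, it follows that
\[
\int_Z\abs{b}^2\le\frac{512\,\kappa\log m}{m^{1/4}\,n}\le\frac1{2m}.
\]
This and~\eqref{eqn:on_Y} contradict~\eqref{eqn:face}.
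\end{proof}


\section{Bounds for Binary Arrays}

Theorem~\ref{thm:plane} gives no growth of $M(A)$ when $m$ is bounded, for example for arrays of size $2\times n$. To treat such arrays we use the fact that the entries of a binary array are integers.

\subsection{Auxiliary Results}

In this subsection $(a_j)$ is a binary sequence of length $n$, and
\[
S(y):=\frac1n\,\bigg\lvert\sum_ja_j\,e(jy)\bigg\rvert^2
\]
is its \emph{spectrum}, so that $\int S=1$. For a positive integer $L$, let $T_L$ be the $L\times L$ matrix with entries
\[
(T_L)_{jk}:=\int e((j-k)y)\,S(y)\,dy=\frac1n\sum_{i\in\Z}a_{i+j}a_{i+k}\quad\mbox{for $0\le j,k<L$}.
\]
This matrix is real, symmetric, and positive definite. For a function $Q$ on the unit circle we write
\[
\|Q\|_S^2:=\int\abs{Q(e(y))}^2S(y)\,dy.
\]

A theorem of Szeg\H{o}, in a form due to Helson, says that a doubly infinite sequence taking finitely many values is periodic if its spectrum has a gap. Borichev, Sodin, and Weiss~\cite{BSW} give effective versions and references. We need a version for finite sequences and approximate gaps, with polynomial dependence on all parameters. The first step of the next proof, the truncation of an outer function, follows~\cite{BSW}. The use of a Gram determinant to find a small polynomial with integer coefficients goes back to Hilbert~\cite{Hil}.

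\begin{lemma}
\label{lem:integer_poly}
Let $1\le R\le n$ and $1/n\le\sigma\le1$. Let $G\subseteq\T$ be a union of at most $R$ disjoint arcs such that
\[
\abs{G}\ge0.49\quad\mbox{and}\quad\int_GS\le\sigma.
\]
Then there exist a positive integer $\ell\ll R\log n$ and a nonzero polynomial $Q\in\Z[z]$ of degree less than $\ell$ such that $\|Q\|_S^2\le6\ell\sigma^{2/5}$.
\end{lemma}
\begin{proof}
Put $h:=1/(200R)$. Remove a piece of length $h$ from both ends of each arc of $G$, discarding the arcs shorter than $2h$. The remaining set $G'$ has measure $\mu\ge0.48$. Let $H$ be the analytic function on the open unit disc whose real part is the Poisson integral of the indicator function of $G'$, normalised by $H(0)=\mu$. Define
\[
\Psi(z):=\sigma^{(\mu-H(z))/2}.
\]
Then $\Psi(0)=1$, and $\abs{\Psi}^2\le\sigma^{\mu-1}\le n$ throughout the disc.

Let $r:=1-1/(10^4R)$. For $0<\abs{t}\le\frac12$, the Poisson kernel satisfies
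\[
\frac{1-r^2}{\abs{e(t)-r}^2}\le\frac{1-r}{4t^2}.
\]
A point $y\notin G$ has distance at least $h$ from $G'$, so the real part of $H(re(y))$ is at most $(1-r)/(2h)=0.01$. Writing $\Psi_r(z):=\Psi(rz)$ and integrating separately over $\T\setminus G$ and $G$, we obtain
\[
\|\Psi_r\|_S^2\le\sigma^{\mu-0.01}+\sigma^{\mu-1}\sigma\le2\sigma^{0.47}.
\]
The $k$th Taylor coefficient of $\Psi_r$ has magnitude at most $\sqrt n\,r^k$. Since $R\le n$, there is therefore a positive integer $k_0\ll R\log n$ such that the Taylor polynomial $Q_0$ of $\Psi_r$ of order $k_0$ differs from $\Psi_r$ by at most $1/n$ on the unit circle. Thus
\begin{equation}
Q_0(0)=1\quad\mbox{and}\quad\|Q_0\|_S^2\le4\sigma^{0.47}+2n^{-2}\le6\sigma^{0.47}.   \label{eqn:Q0}
\end{equation}

Put $\ell:=10k_0$. The matrix $T_\ell$ is the Gram matrix of $1,z,\dots,z^{\ell-1}$ for the norm $\|\cdot\|_S$. Its determinant is the product, over $0\le k<\ell$, of the squared distance from $z^k$ to the span of $z^{k+1},\dots,z^{\ell-1}$. Each factor is at most~$1$. For $k<\ell-k_0$, the polynomial $z^kQ_0(z)$ and~\eqref{eqn:Q0} show that the factor is at most $6\sigma^{0.47}$. Hence
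\[
(\det T_\ell)^{1/\ell}\le(6\sigma^{0.47})^{9/10}\le6\sigma^{2/5}.
\]
The ellipsoid $\{q\in\R^\ell:q^{\mathsf T}T_\ell\,q\le\ell\,(\det T_\ell)^{1/\ell}\}$ has the same volume as a ball of radius $\sqrt\ell$, and this volume is at least $2^\ell$. By Minkowski's theorem, the ellipsoid contains a nonzero integer vector. We take this vector as the list of coefficients of $Q$.
\end{proof}

Such a polynomial gives a linear recurrence that the sequence satisfies at most positions. We now show that this forces the spectrum to be concentrated.

\begin{lemma}
\label{lem:recurrence}
Let $Q\in\Z[z]$ be a nonzero polynomial of degree less than $\ell$, and suppose that $\|Q\|_S^2\le\eps$. Then
\[
\int S^2\ge\frac1{16\,\eps\ell}.
\]
\end{lemma}
\begin{proof}
Since $\int S^2\ge1$, we may assume that $\eps\ell\le\frac12$. Then $L:=\lfloor1/(2\eps)\rfloor$ satisfies $L\ge\ell$ and $L\ge1/(4\eps)$. Write $Q(z)=\sum_jq_jz^j$. The numbers $\sum_jq_ja_{k-j}$, for $k\in\Z$, are integers whose squares sum to $n\|Q\|_S^2$. Hence at most $\eps n$ of them are nonzero.

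Let $D$ be the space of vectors $(t_0,\dots,t_{L-1})\in\R^L$ satisfying
\[
\sum_{j=0}^{\ell-1}q_jt_{k-j}=0\quad\mbox{for $\ell-1\le k<L$}.
\]
These equations are linearly independent because $Q\ne0$, so that $\dim D=\ell-1$. For $i\in\Z$, let $v_i$ be the column vector with entries $a_i,\dots,a_{i+L-1}$. Then $nT_L=\sum_iv_iv_i^{\mathsf T}$, and all but at most $\eps nL$ of the vectors $v_i$ belong to $D$.

Let $\Pi$ be the orthogonal projection onto $D$. Since $\tr T_L=L$ and each $v_i$ has squared norm at most $L$,
\[
\tr(\Pi T_L)=\frac1n\sum_i\abs{\Pi v_i}^2\ge L-\eps L^2\ge\frac L2.
\]
On the other hand, the Cauchy--Schwarz inequality and Parseval's identity give
\[
\big(\tr(\Pi T_L)\big)^2\le\ell\sum_{j,k}(T_L)_{jk}^2\le\ell L\int S^2.
\]
Therefore $\int S^2\ge L/(4\ell)\ge1/(16\eps\ell)$.
\end{proof}

\subsection{The Merit Factor and the Peak Sidelobe Level}

We apply the two preceding lemmas to the first row of a two-dimensional array.

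\begin{theorem}
\label{thm:thin}
Let $A$ be a binary array of size $m\times n$, where $2\le m\le n$. Then
\[
F(A)\ll mn\,\Big(\frac mn\Big)^{1/20}\quad\mbox{and}\quad M(A)\gg\Big(\frac nm\Big)^{1/40}.
\]
\end{theorem}
\begin{proof}
We use the notation of Section~\ref{sec:slices}, and put $E:=mn/F(A)=mn\eta^2$. By~\eqref{eqn:MF}, both assertions follow once we show that $E\gg(n/m)^{1/20}$. Theorem~\ref{thm:plane} gives
\[
E\gg\min\Big\{\frac nm,\,\frac m{\log m}\Big\},
\]
which suffices if $m\ge n^{1/19}$ or if $n$ is bounded. It is therefore enough to derive a contradiction from the assumptions that $n$ is large,
\[
m<n^{1/19},\quad\mbox{and}\quad E<n^{1/20}.
\]
Under these assumptions,
\begin{equation}
8m\eta=8\,(Em/n)^{1/2}\le n^{-0.44}.   \label{eqn:m_eta}
\end{equation}

Remove from $\T$ the arcs supplied by Lemma~\ref{lem:arcs}. What remains is a union of at most $R:=25n^{1/20}$ disjoint arcs of regular points, of total length at least $1-48E/n\ge0.98$. On each of these arcs $w$ is continuous and integer-valued, and hence constant. Either the arcs with $w\ge N/2$ or the arcs with $w\le N/2$ have total length at least $0.49$. Reversing $A$ if necessary, we may assume the former. Let $G$ be the union of the arcs with $w\ge N/2$.

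The spectrum of the binary sequence $(a_{0j})$ is $S=m\abs{b}^2$. Since $\Delta=0$ on $G$, it follows from~\eqref{eqn:J3} and~\eqref{eqn:m_eta} that
\[
\int_GS\le8m\int\delta\le8m\eta\le n^{-0.44}.
\]
Apply Lemma~\ref{lem:integer_poly} with $\sigma=n^{-0.44}$, and then Lemma~\ref{lem:recurrence}. This gives
\begin{equation}
\int S^2\gg\frac{\sigma^{-2/5}}{(R\log n)^2}\gg\frac{n^{0.076}}{(\log n)^2}.   \label{eqn:S_large}
\end{equation}
However, $S\le m(1+\delta)$ by~\eqref{eqn:b_trivial}, so that
\[
\int S^2\le m+\int m\delta S\le m+\tfrac12m^2\eta^2+\tfrac12\int S^2.
\]
Using~\eqref{eqn:m_eta} once more, we find that $\int S^2\le3m<3n^{0.053}$. This contradicts~\eqref{eqn:S_large} for large $n$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}
\label{thm:main}
Let $A$ be a binary array of dimension $d\ge2$ and volume $V$, all of whose sides are at least~$2$. Then
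\[
M(A)\gg\begin{cases}
\sqrt{\log V}&\mbox{for $d=2$}\\
V^{1/300}&\mbox{for $d\ge3$}.
\end{cases}
\]
In particular, for each $K$ there are only finitely many such arrays, over all dimensions $d\ge2$, that satisfy $M(A)\le K$.
\end{theorem}
\begin{proof}
If $d=2$, then Theorems~\ref{thm:plane} and~\ref{thm:thin} give
\[
M(A)^2\gg\log m+(n/m)^{1/20}\gg2\log m+\log(n/m)=\log V.
\]

Now let $d\ge3$, and put $U:=n_2\cdots n_{d-1}$. Then $U\ge2^{d-2}$ and $U\ge m$. Theorem~\ref{thm:merit} shows that $F(A)\ll\sqrt d\,n_1n_d$. We substitute this into the first inequality of~\eqref{eqn:MF}, and use the fact that $k^2/(2k-1)\ge k^{2/5}$ for every integer $k\ge2$. The result is
\begin{equation}
M(A)^2\gg d^{-1/2}\,U^{2/5}\gg U^{1/3}.   \label{eqn:U}
\end{equation}

Next we form a binary array $A'$ of size $m\times(V/m)$ by moving the entry of $A$ at position $(i_1,\dots,i_d)$ of the box to position
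\[
(i_1,\;i_2+n_2i_3+\cdots+n_2\cdots n_{d-1}i_d).
\]
Then $C_{A'}(u_1,v)$ is the sum of $C_A(u_1,\dots,u_d)$ over the solutions of
\[
u_2+n_2u_3+\cdots+n_2\cdots n_{d-1}u_d=v\quad\mbox{with $\abs{u_k}<n_k$}.
\]
For $k=2,\dots,d-1$ in turn, this equation determines $u_k$ modulo $n_k$, and it then determines $u_d$. Hence there are at most $2^{d-2}$ solutions, and for $v=0$ there is only the zero solution. It follows that $M(A')\le2^{d-2}M(A)\le U\,M(A)$. Theorem~\ref{thm:thin} applied to $A'$ now gives
\[
U\,M(A)\gg(V/m^2)^{1/40}\ge(V/U^2)^{1/40}.
\]
Since $U\ll M(A)^6$ by~\eqref{eqn:U}, we conclude that
\[
V\ll U^{42}M(A)^{40}\ll M(A)^{292},
\]
which implies the stated bound. The final assertion follows because there are only finitely many binary arrays of each volume.
\end{proof}


\section{Concluding Remarks}

We have shown that the least peak sidelobe level of a binary array tends to infinity with the volume, as long as the dimension is at least~$2$. The second dimension enters through Lemmas~\ref{lem:arcs} and~\ref{lem:winding}: the integer $w(y)$ can change only where the generating function is far from having constant magnitude. A sequence has a single slice, and we do not know of a substitute for this constraint that would settle Turyn's original conjecture.

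We have not tried to optimise the exponents in Theorems~\ref{thm:thin} and~\ref{thm:main}. Our results are weakest for two-dimensional arrays that are nearly square. For binary arrays of size $n\times n$, it remains open whether the least value of $M(A)$ grows like a power of $n$, and whether $F(A)=o(n^2)$. Any improvement in the exponent of the bound $F(A)\ll n^2$ that is valid for all unimodular arrays would also say something about sequences. Indeed, if $B=(b_i)$ is a unimodular sequence of length $n$, then the array $A=(b_ib_j)$ satisfies
\[
1+\frac1{F(A)}=\Big(1+\frac1{F(B)}\Big)^2.
\]
Such an improvement would thus save a power of $n$ in the trivial bound $F(B)\le n^2/2$.

Finally, we do not know whether the factor $\sqrt d$ is needed in the bound $F(A)\ll\sqrt d\,n^2$. In particular, it would be interesting to decide whether the merit factor of the binary arrays of size $2\times\cdots\times2$ studied in~\cite{GP} is bounded.


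\end{document}
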